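\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\I}{\mathcal I}
\newcommand{\tI}{\widetilde{\mathcal I}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\mathsf d}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity of polynomial submodules]{Rigidity and the local description of submodules generated by polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The closure $[\I]$ of an arbitrary polynomial ideal $\I$ in the Hardy module of the polydisc or the ball, in any number of variables, is shown to be
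$$\{f\in H^2(\Omega): f_w\in\I\cO_w \text{ for all } w\in\Omega\}.$$
The same is true in $H^p$, $1<p<\infty$, and in the weighted Bergman spaces. For these modules, the Rigidity theorem follows with no assumption on the algebraic components of the zero variety. So does the conjecture of Douglas and Paulsen on closed ideals. The proof rests on a division lemma that is uniform over all affine images of the ideal. An example shows that the conclusion fails for modules slightly smaller than the Hardy module.
\end{abstract}
\maketitle

\section{Preliminaries}

By Beurling's theorem, the closure of a polynomial ideal in $H^2(\D)$ depends only on the zeros of the ideal in the open disc and on their multiplicities. Zeros on the circle leave no trace. In several variables, even the equivalence class of the closure tends to remember the ideal, but the effect of zeros on the boundary is much less clear.

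Let $\Omega\subset\C^m$ be a bounded domain. By a \emph{module on $\Omega$} we mean a Hilbert module over $\C[\underline z]$ which consists of holomorphic functions on $\Omega$ and has a reproducing kernel. Such a module $\mathcal M$ is in the class $\mathfrak B_1(\Omega^*)$ of \cite{bmp} if $\dim\mathcal M/\mathfrak m_w\mathcal M<\infty$ for all $w\in\Omega$. Its sheaf model is the subsheaf of $\cO_\Omega$ that it generates. For the closure $[\I]$ of a polynomial ideal, the stalk at $w$ is $\I\cO_w$. Biswas and Misra used this model to prove the following form of a theorem of Douglas, Paulsen, Sah and Yan \cite{dpsy}. The algebraic components in it are the varieties of all the associated primes.

\smallskip\noindent\textsf{Rigidity theorem} \cite[Theorem 3.1]{bm}. Let $[\I]$ and $[\tI]$ be in $\mathfrak B_1(\Omega^*)$. Suppose that their zero sets have dimension at most $m-2$, and that every algebraic component of $V(\I)$ and $V(\tI)$ meets $\Omega$. If $[\I]$ and $[\tI]$ are equivalent, then $\I=\tI$.
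\smallskip

The proof shows that equivalent modules have the same sheaf. A component which only touches the boundary is invisible to the sheaf, and the assumption on the components excludes it. To remove the assumption, one must decide whether the module sees such a component.

Let $\I^\Omega$ be the intersection of those primary components of $\I$ whose varieties meet $\Omega$; it is $\C[\underline z]$ if there are none. For a space $\cH$ of holomorphic functions on $\Omega$ containing the polynomials, put
$$\cH(\I)=\{f\in\cH: f_w\in\I\cO_w\text{ for all }w\in\Omega\}.$$
By Krull's theorem, $f_w\in\I\cO_w$ if and only if $q(D)f|_w=0$ for all $q$ in the characteristic space $\mathbb V_w(\I)$. So $\cH(\I)$ is closed in each of the spaces considered below. Since $\cO_w$ is faithfully flat over the localization of $\C[\underline z]$ at $w$, we have
\begin{equation}\label{contr}
[\I]\subseteq\cH(\I),\qquad \cH(\I)\cap\C[\underline z]=\I^\Omega .
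\end{equation}

\noindent\textsf{Question}: Let $\cH$ be a Hardy or a Bergman module.
\begin{enumerate}
\item Does the sheaf determine the submodule, that is, is $[\I]=[\I^\Omega]$?
\item Is it even true that $[\I]=\cH(\I)$?
\end{enumerate}

For $H^2(\D^m)$, an affirmative answer to (1) is equivalent to the conjecture of Douglas and Paulsen (see \cite{g1,g2}): an ideal is relatively closed in $\C[\underline z]$ if and only if all its algebraic components meet $\D^m$. It amounts to saying that polynomials with no common zero in $\D^m$ generate a dense ideal. This is known for one polynomial \cite{ngn} and for $m=2$ \cite{g1}. It is also known if the zero set becomes finite after the greatest common divisor is removed \cite{ms}. The general case appears among the open questions in \cite[\S1.9(B)]{nik}.

The answer to (2) is known to be affirmative for homogeneous ideals and for ideals of finite codimension. In Bergman spaces it is also known under hypotheses of transversality to the boundary; see \cite{ps} and \cite[Theorem 6.3]{dty}. The property in (2) is assumed in \cite[Lemma 4.1]{bm}.

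We show that the answer to (2), and hence to (1), is affirmative for \emph{every} ideal when $\Omega$ is the polydisc or the ball (Theorem \ref{main}). It follows that, for zero sets of dimension at most $m-2$,
$$[\I]\text{ and }[\tI]\text{ are equivalent}\iff \I^\Omega=\tI^\Omega,$$
with no condition on the components (Theorem \ref{rigid}). Together with a theorem of Guo, this classifies all the Hardy submodules $[\I]$, without the assumption on the dimension (Corollary \ref{class}). We also prove that $[\I]\subseteq H^2(\D^m)$ is always in $\mathfrak B_1(\Omega^*)$. This is assumed in the description of the joint kernel in \cite[Theorem 2.9]{bm}, and was avoided in \cite{bms} by weakening the definition of the class. We make no claim about other domains.

The method is closest to that of the recent proofs of the homogeneous Arveson--Douglas conjecture \cite{bd,dft}. Both use the compactness of a family of affine images of an ideal. Uniform local division, followed by descent along a resolution, is central to \cite{dft}, and the case $A=\emptyset$ of Lemma \ref{div} below is essentially Theorem C there. The weights in our integral formula are those of Berndtsson and Andersson \cite{ba,a}. The main new difficulty is the Hardy module of the polydisc, where division on Whitney boxes loses a power of a logarithm. We divide instead on larger boxes, adapted to the ideal, and show that they satisfy a Carleson estimate.

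Section \ref{sdiv} contains the division lemma, and Section \ref{sapp} the local description of $[\I]$. The Rigidity theorem is in Section \ref{srig}. Examples are collected in the last section.

\subsection{\sf Index of notations}\mbox{}

\smallskip
\begin{tabular}{ll}
$\Omega$ & from now on, the polydisc $\D^m$ or the unit ball $\B^m$\\
$\cP_n$, $\I_n$ & the polynomials of degree at most $n$; $\I\cap\cP_n$\\
$\mathbb V_w(\I)$ & $\{q\in\C[\underline z]: q(D)h|_w=0 \text{ for all } h\in\I\}$\\
$\delta$, $\delta_j$ & $1-|\zeta|^2$ for $\zeta\in\B^m$; $1-|\zeta_j|$ for $\zeta\in\D^m$\\
$\mathcal A^p_\lambda(\Omega)$ & Bergman space with weight $\delta^\lambda$ or $\prod_j\delta_j^{\lambda_j}$, where $\lambda,\lambda_j>-1$\\
$\Pi[u]$ & the Poisson integral on $\D^m$, the Poisson--Szeg\H o integral on $\B^m$\\
$\zeta_A$, $A^c$ & $(\zeta_j)_{j\in A}$ and the complement of $A\subseteq\{1,\dots,m\}$\\
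$C$ & a constant, which may depend on $\I$ and on $f$
\end{tabular}

\section{Division by an ideal at every scale}\label{sdiv}

Fix a non-zero ideal $\I$. Give $\cP_n$ the inner product in which the monomials are orthonormal. For an invertible affine map $a$ of $\C^m$, the sequence $a^*\I=(\{q\circ a:q\in\I_n\})_{n\ge0}$ is a point of the compact space $\prod_n\mathrm{Gr}(\dim\I_n,\cP_n)$. Let $\mathfrak X$ be the closure of the set of these points.

Every $J=(J_n)\in\mathfrak X$ satisfies $\cP_1J_n\subseteq J_{n+1}$, so $J_\infty=\bigcup J_n$ is an ideal. The polynomials $z_0^nq(z/z_0)$, $q\in J_n$, span a homogeneous ideal $J^h$ of $\C[z_0,\underline z]$, whose Hilbert function is independent of $J$. By a theorem of Bigatti and Hulett \cite{big,hul}, the graded Betti numbers of a homogeneous ideal are at most those of the lexicographic ideal with the same Hilbert function. We may therefore fix $\ell\ge m$ such that
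\begin{equation}\label{tor}
\mathrm{Tor}_k(J^h,\C)_n=0\qquad(n>\ell,\ k\ge0,\ J\in\mathfrak X).
\end{equation}

Let $\zeta$ be a second variable in $\C^m$. For $0\le k\le m$, let $E_k(J)$ be the space of forms $\sum_{|S|=k}q_S(z)\,d\zeta_S$ with $q_S\in J_{\ell-k}$, and let $E_{-1}(J)=\C$. Write $\iota$ for contraction with $\sum_j(\zeta_j-z_j)\partial/\partial\zeta_j$. Define $\dd:E_k(J)\to E_{k-1}(J)$, depending on $\zeta$, by $\dd=\iota$ for $k\ge1$ and $\dd q=q(\zeta)$ for $k=0$. The substitution $\zeta=a(\zeta')$, $z=a(z')$ takes $E_k(\I)$ onto $E_k(a^*\I)$ and commutes with $\dd$. Finally, put
$$\beta_j(J)=\sup\{\mathrm{dist}(\partial_jq,J_\ell):q\in J_\ell,\ \|q\|\le1\}.$$
This is a continuous function on $\mathfrak X$.

\begin{lem}\label{res}
For $J\in\mathfrak X$, the complex of sheaves in the variable $\zeta$
$$0\to\cO\otimes E_m(J)\to\cdots\to\cO\otimes E_0(J)\to\cO$$
is exact, and the last map has image $J_\infty\cO$. If $\beta_j(J)=0$ for all $j\in A$, then the complex obtained by setting $\zeta_A=0$ is also exact.
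\end{lem}

\begin{proof}
Let $\mathcal C(n)$ be the complex with terms $\C[\zeta]\otimes\Lambda^k\C^m\otimes J_{n-k}$, $0\le k\le m$, and differential $\iota$. The quotient $\mathcal C(n)/\mathcal C(n-1)$ is $\C[\zeta]$ tensored with the degree $n$ part of the Koszul complex of $-z_1,\dots,-z_m$ on $J^h/z_0J^h$. Since $z_0$ is not a zero divisor on $J^h$, that part has homology $\mathrm{Tor}(J^h,\C)_n$. By \eqref{tor}, $\mathcal C(\ell)$ has the same homology as $\bigcup_n\mathcal C(n)$.

This union is the Koszul complex of the regular sequence $\zeta_j-z_j$ on $\C[\zeta]\otimes J_\infty$, and it resolves $J_\infty$ by setting $z=\zeta$. Thus $\mathcal C(\ell)$ is a free resolution of $J_\infty$. In particular, $J_\ell$ generates $J_\infty$.

If $\beta_j(J)=0$ for $j\in A$, then $J_\infty$ is invariant under these $\partial_j$. Hence it is generated by polynomials which do not involve $z_A$. So $\C[\zeta]/J_\infty$ is free over $\C[\zeta_A]$, and its resolution stays exact modulo $\zeta_A$. Both assertions now follow from the flatness of $\cO$ over the polynomial ring.
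\end{proof}

For a compact product $K$ of convex sets, let $\mathcal B(K)$ be the Banach space of continuous functions on $K$ that are holomorphic in the interior. We use Douady's theorem on privileged neighbourhoods \cite[\S7]{dou}: \emph{if $0\to\cO^{r_m}\to\cdots\to\cO^{r_{-1}}$ is exact near $0$, then there are arbitrarily small such neighbourhoods $K$ of $0$ for which $0\to\mathcal B(K)^{r_m}\to\cdots\to\mathcal B(K)^{r_{-1}}$ is exact, with all images closed and complemented.}

The next lemma says that division is uniform on $\mathfrak X$. Moreover, the variables in which the ideal is nearly translation invariant may be treated as parameters.

\begin{lem}\label{div}
There are $\eta,c\in(0,1)$ and $C$ with the following property. Let $J\in\mathfrak X$ satisfy $\beta_j(J)\le\eta$ for all $j\in A$, let $W\subseteq(c\D)^A$ be open, and let $0\le k\le m$. Suppose that $y:W\times\D^{A^c}\to E_{k-1}(J)$ is holomorphic and locally in the range of $\dd$. Then $y=\dd x$ for a holomorphic $x:W\times(c\D)^{A^c}\to E_k(J)$ with
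$$\|x(\zeta)\|\le C\sup\{\|y(\tilde\zeta)\|:\tilde\zeta_A=\zeta_A\}.$$
\end{lem}

\begin{proof}
Fix $A$, and fix $J^0\in\mathfrak X$ with $\beta_j(J^0)=0$ for $j\in A$. Let $\dd^0$ be the differential of $J^0$ at $\zeta_A=0$. Lemma \ref{res} and Douady's theorem give a compact neighbourhood $K\subset\D^{A^c}$ of $0$ and bounded maps $h:X_{k-1}\to X_k$, where $X_k=\mathcal B(K)\otimes E_k(J^0)$, such that $\dd^0h+h\dd^0=1$ on $X_k$ for $k\ge0$. (If $A^c=\emptyset$, then $K$ is a point and this is linear algebra.)

For $J$ near $J^0$, identify $E_k(J)$ with $E_k(J^0)$ by orthogonal projection. For small $\zeta_A$, the differential $\dd$ of $J$ then acts on the spaces $X_k$. It is holomorphic in $\zeta_A$, and so close to $\dd^0$ that $R=\dd h+h\dd$ satisfies $\|R-1\|\le\frac12$ on $X_k$, $k\ge0$. The closed subspace $\ker\dd$ is invariant under $R$, hence under $R^{-1}$. If $y=\dd x_0$, then $R^{-1}hy=x_0-R^{-1}\dd hx_0$, and therefore $\dd R^{-1}hy=y$.

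Let $y$ be as in the statement. By Cartan's Theorem B on $\D^{A^c}$, each $y(\zeta_A,\cdot)$ is of the form $\dd x_0$. So $x=R^{-1}hy$ is a solution on $W\times\operatorname{int}K$. It is holomorphic and obeys the required bound.

Finitely many such neighbourhoods cover the compact set $\{J:\beta_j(J)=0,\ j\in A\}$. They also cover $\{J:\beta_j(J)\le\eta,\ j\in A\}$ when $\eta$ is small. As there are finitely many $A$, the lemma follows.
\end{proof}

\section{Construction of the approximating functions}\label{sapp}

Let $f$ be holomorphic on $\Omega$, with $f_w\in\I\cO_w$ for all $w\in\Omega$. Let $\Phi$ be a \emph{majorant} of $f$. By this we mean that $\Phi>0$, that $|f|\le C\Phi$, and that $\Phi$ varies by at most a fixed factor on every Bergman ball of radius one. Such a function grows at most like a power of $1/\delta$, or of $1/\prod\delta_j$. If $0\ne f\in H^p(\Omega)$, then $\Pi[|f|]$ is a majorant.

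\subsection{\sf The boxes}
To each $\xi\in\Omega$ we shall attach an invertible matrix $L_\xi$. Put
$$a_\xi(\zeta')=\xi+L_\xi\zeta',\qquad B(\xi,t)=a_\xi(t\D^m).$$
For $y\in E_k(\I)$, let $\|y\|_\xi$ be the norm of its image in $E_k(a_\xi^*\I)$. We require two properties, for some $t_*>0$ and $M\ge1$.

\begin{enumerate}
\item[\sf(B1)] If $B(\xi,t_*)$ meets $B(\tilde\xi,t_*)$, then $L_{\tilde\xi}^{-1}L_\xi$ has norm at most $M$ on $(\C^m,\|\cdot\|_\infty)$.
\item[\sf(B2)] For each $t\in(0,t_*]$ there are $t'\in(0,t]$ and $C$, independent of $\xi$, such that the following holds. If $y:\Omega\cap B(\xi,t)\to E_{k-1}(\I)$ is holomorphic, locally in the range of $\dd$, and $\|y(\zeta)\|_\xi\le\Phi(\zeta)$, then $y=\dd x$ on $\Omega\cap B(\xi,t')$ with $x$ holomorphic and $\|x(\zeta)\|_\xi\le C\Phi(\zeta)$.
\end{enumerate}

On the ball, choose $L_\xi$ so that $|L_\xi^{-1}v|^2=|v|^2/\delta+|\langle v,\xi\rangle|^2/\delta^2$, where $\delta=\delta(\xi)$. This is the Bergman metric, up to a constant. For small $t_*$, the box $B(\xi,t_*)$ lies in the Bergman ball of radius one about $\xi$, and {\sf(B1)} follows. Property {\sf(B2)} is Lemma \ref{div} with $A=\emptyset$, for the affine map $\zeta'\mapsto a_\xi(t\zeta')$.

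On the polydisc the boxes depend on $\I$. Let $q_1,\dots,q_\nu$ be a basis of $\I_\ell$. The coordinates of $\bigwedge_iq_i(\xi+\cdot)$ in the monomial basis of $\Lambda^\nu\cP_\ell$ are polynomials in $\xi$. Let $\mathcal F$ be the finite set of all non-zero polynomials among these coordinates and their partial derivatives of all orders.

\begin{lem}\label{plu}
If $a(z')=(\xi_j+r_jz'_j)_j$ with all $r_j>0$, and $\Delta=a(\D^m)$, then
$$\beta_j(a^*\I)\le Cr_j\max_{P\in\mathcal F}\frac{\sup_\Delta|\partial_jP|}{\sup_\Delta|P|}.$$
\end{lem}

\begin{proof}
The coordinates of $\Theta=\bigwedge_iq_i\circ a$ have the form $r^\alpha P(\xi)$, with $P\in\mathcal F\cup\{0\}$. The derivation induced by $\partial/\partial z_j'$ sends $\Theta$ to $r_j\,\partial\Theta/\partial\xi_j$. Computing it in an orthonormal basis of $(a^*\I)_\ell$ gives $\beta_j(a^*\I)\|\Theta\|\le r_j\|\partial\Theta/\partial\xi_j\|$. Translations of $z'$ by vectors in $\D^m$ act on $\Lambda^\nu\cP_\ell$ with bounded norms. Hence $r^\alpha\sup_\Delta|P|\le C\|\Theta\|$ for each coordinate. The two inequalities prove the lemma.
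\end{proof}

For $\xi\in\D^m$, let $|P|_\xi$ be the maximum of $|P|$ on $Q(\xi)=\{z:|z_j-\xi_j|\le\delta_j(\xi)\text{ for all }j\}$. Define
\begin{equation}\label{rho}
\frac1{\rho_j(\xi)}=\max\Big\{1,\ \max_{P\in\mathcal F}\frac{|\partial_jP|_\xi}{|P|_\xi}\Big\},\qquad L_\xi=\mathrm{diag}(\rho_1(\xi),\dots,\rho_m(\xi)).
\end{equation}
Bernstein's inequality gives the first estimate below. The second follows from Taylor's formula, because $\mathcal F\cup\{0\}$ is closed under differentiation:
\begin{equation}\label{tay}
\delta_j\le C\rho_j,\qquad \sup_{B(\xi,t)}|\partial^\alpha P|\le C_t\,\rho(\xi)^{-\alpha}|P|_\xi\quad(P\in\mathcal F,\ t>0).
\end{equation}

\begin{lem}
The boxes defined by \eqref{rho} satisfy {\sf(B1)} and {\sf(B2)}.
\end{lem}

\begin{proof}
Let $\zeta\in\Omega\cap B(\xi,t)$ with $t\le1$. Both $Q(\xi)$ and $Q(\zeta)$ lie in $B(\xi,C)$. Each point of one is within $2t\rho_j(\xi)$ of a point of the other, in the $j$th coordinate, for all $j$. By \eqref{tay}, $\big||P|_\zeta-|P|_\xi\big|\le Ct|P|_\xi$ for $P\in\mathcal F$. If $t=t_*$ is small, it follows that $\frac14\le\rho_j(\zeta)/\rho_j(\xi)\le4$. Two discs with centres in $\D$ which meet do so on the segment joining the centres. So boxes which meet do so inside $\Omega$, and {\sf(B1)} holds with $M=16$.

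For {\sf(B2)}, let $0<s\le t$, and evaluate $\rho_j,\delta_j$ at $\xi$. Put
$$A=\{j:\delta_j\le s\rho_j\},\qquad r_j=\begin{cases}s\rho_j,&j\in A,\\ \min(t\rho_j,\delta_j/2),&j\notin A.\end{cases}$$
Then $s\rho_j/2\le r_j\le t\rho_j$. Also $r_j\ge c_t\delta_j$, with $c_t>0$ independent of $s$. Take $a$ and $\Delta$ as in Lemma \ref{plu}. Since the degrees in $\mathcal F$ are bounded, $|P|_\xi\le C_t\sup_\Delta|P|$. Lemma \ref{plu} and \eqref{tay} now give $\beta_j(a^*\I)\le C_ts$ for $j\in A$. Fix $s$, depending on $t$ but not on $\xi$, so that this is at most $\eta$.

Apply Lemma \ref{div} with $W=\{\zeta'_A\in(c\D)^A:\xi_j+r_j\zeta_j'\in\D,\ j\in A\}$. We have
$$a(W\times\D^{A^c})\subseteq\Omega\cap B(\xi,t),\qquad \Omega\cap B(\xi,cs/2)\subseteq a(W\times(c\D)^{A^c}).$$
The supremum in that lemma moves only the coordinates $j\notin A$, and keeps them within $\delta_j/2$ of $\xi_j$. This changes $\Phi$ by a bounded factor. The norms defined by $a$ and by $a_\xi$ are comparable. So {\sf(B2)} holds with $t'=cs/2$.
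\end{proof}

\subsection{\sf Patching the local solutions}
We now consider differential forms in $\zeta\in\Omega$ whose coefficients are smooth in $\zeta$ and are polynomials in $z$, of degree at most $n:=\ell+m+1$. As in \cite{a}, put $\nabla=\iota-\db$. This is an antiderivation with $\nabla^2=0$.

Given such a form $V$ and $\xi\in\Omega$, substitute $\zeta=a_\xi(\zeta')$, $z=a_\xi(z')$, and expand $V$ in the terms $(z'-\zeta')^\alpha\,d\zeta'_S\wedge d\bar\zeta'_{S'}$. We say that $V$ is \emph{dominated} if the resulting coefficients, and their derivatives in $\bar\zeta'$ of order at most $m$, are bounded at $\zeta'=0$ by $C\Phi(\xi)$, with $C$ independent of $\xi$.

\begin{prop}\label{patch}
There is a dominated form $U=U_0+\dots+U_m$, where $U_k$ has bidegree $(k,k)$ and coefficients in $\I_\ell$, such that $\nabla U=0$ and $U_0(\zeta,\zeta)=f(\zeta)$.
\end{prop}

\begin{proof}
With the notation of {\sf(B2)}, put $t_{-1}=t_*$, $t_k=(t_{k-1}/2M)'$ and $\tau=t_m/4M$. We first make a partition of unity, as for a slowly varying metric \cite[\S1.4]{hor}. Choose a maximal family of points $\xi_i\in\Omega$ for which the boxes $B(\xi_i,\tau/4M)$ are disjoint, and let $B_i=B(\xi_i,\tau)$. By {\sf(B1)}, the boxes $B(\xi_i,\tau/2)$ cover $\Omega$. By {\sf(B1)} and a comparison of volumes, each $B(\xi,\tau)$ meets a bounded number of the $B_i$.

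Transplant a fixed bump function by the maps $a_{\xi_i}$ and divide by the sum. This gives a partition of unity $\{\psi_i\}$ on $\Omega$, subordinate to $\{B_i\}$. The derivatives of $\psi_i\circ a_\xi$ at $0$ of any given order are bounded uniformly in $i$ and $\xi$. If $B_i$ meets $B_{i'}$, then the norms $\|\cdot\|_{\xi_i}$ and $\|\cdot\|_{\xi_{i'}}$ are comparable, and
\begin{equation}\label{incl}
B(\xi_i,t_k/2M)\subseteq B(\xi_{i'},t_k).
\end{equation}

Whenever $B_{i_0},\dots,B_{i_k}$ have a common point in $\Omega$, we construct a holomorphic map $x_{i_0\dots i_k}:\Omega\cap B(\xi_{i_0},t_k)\to E_k(\I)$ with $\|x_{i_0\dots i_k}\|_{\xi_{i_0}}\le C\Phi$, such that
\begin{equation}\label{cech}
\dd x_{i_0}=f,\qquad \dd x_{i_0\dots i_k}=\sum_{l=0}^k(-1)^lx_{i_0\dots\widehat{i_l}\dots i_k}\quad(1\le k\le m).
\end{equation}
For $k=0$, use Lemma \ref{res} and {\sf(B2)}. For $k\ge1$, the right hand side is defined on $\Omega\cap B(\xi_{i_0},t_{k-1}/2M)$ by \eqref{incl}. It is annihilated by $\dd$, by the previous step. So it is locally in the range of $\dd$ by Lemma \ref{res}, and {\sf(B2)} applies again. Put
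$$U_k=(-1)^{k(k+1)/2}\sum\psi_{i_0}\,\db\psi_{i_1}\wedge\dots\wedge\db\psi_{i_k}\wedge x_{i_0\dots i_k}.$$
Clearly $U_0(\zeta,\zeta)=f(\zeta)$. Since $\sum\psi_i=1$ and $\sum\db\psi_i=0$, only the term $l=0$ of \eqref{cech} survives in $\iota U_{k+1}$. Thus $\iota U_{k+1}=\db U_k$, that is, $\nabla U=0$. The coefficients of $x_{i_0\dots i_k}$ in powers of $z-\zeta$ are holomorphic in $\zeta$. Derivatives in $\bar\zeta$ therefore fall only on the $\psi_i$, and $U$ is dominated.
\end{proof}

\subsection{\sf The integral formula}
Let $N$ be a large integer. On the ball, put
$$b=\frac{1-|\zeta|^2}{1-\langle z,\zeta\rangle},\qquad \sigma=\frac{\sum\bar\zeta_jd\zeta_j}{1-\langle z,\zeta\rangle},\qquad g=\frac{(1-\nabla\sigma)^N}{(2\pi i)^m}=\frac{(b+\db\sigma)^N}{(2\pi i)^m}.$$
Then $\nabla g=0$. The $(m,m)$ part of $g$ is
$$\frac{N!}{\pi^m(N-m)!}\,\frac{(1-|\zeta|^2)^{N-m}}{(1-\langle z,\zeta\rangle)^{N+1}}\,dV,$$
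which is a weighted Bergman kernel. On the polydisc, let $g$ be the product of the corresponding forms in one variable:
$$g=\frac1{(2\pi i)^{m}}\bigwedge_j\big(b_j^N+k_j\,d\bar\zeta_j\wedge d\zeta_j\big),\quad b_j=\frac{1-|\zeta_j|^2}{1-z_j\bar\zeta_j},\quad k_j=\frac{N(1-|\zeta_j|^2)^{N-1}}{(1-z_j\bar\zeta_j)^{N+1}},$$
and let $b=\prod b_j$. In both cases $\int_\Omega fg=f(z)$ if $N$ is large. Here and below we integrate the $(m,m)$ part in $\zeta$.

Fix a smooth increasing function $\chi$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\ep>0$, let $\chi_\ep$ be $\chi(\delta/\ep)$ on the ball and $\prod\chi(\delta_j/\ep)$ on the polydisc. Let $|\cdot|$ denote the norm of a form in the Bergman metric at $\zeta$. For $z\in\overline\Omega$ and any dominated $V$, we claim that
\begin{equation}\label{size}
|V|\le C\Phi|b|^{-n},\qquad |g|\le C|b|^N,\qquad|\db\chi_\ep|\le C.
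\end{equation}
On the polydisc this follows from $\delta_j\le C\rho_j$, $|z_j-\zeta_j|\le|1-z_j\bar\zeta_j|$ and $|b_j|\le2$. On the ball, put $s=|1-\langle z,\zeta\rangle|\ge\delta/2$. Then $|z-\zeta|^2\le2s$ and $|\langle z-\zeta,\zeta\rangle|\le3s$, so $|L_\zeta^{-1}(z-\zeta)|\le C/|b|$. The forms $\sum d\bar\zeta_j\wedge d\zeta_j$ and $\sum\bar\zeta_jd\zeta_j$ have norm $O(\delta)$, and $\sum z_jd\bar\zeta_j$ has norm $O(s)$. Hence $|\db\sigma|\le C|b|$, and \eqref{size} follows.

For a dominated $V$, define
$$G_\ep[V](z)=\int_\Omega\chi_\ep V\wedge g,\qquad G[V](z)=\int_\Omega V\wedge g.$$
Let $\mu$ be the invariant volume on $\Omega$. We take $N$ so large that $\Phi|b|^{N-n}$ is $\mu$-integrable for each $z\in\Omega$. Then $G_\ep[V]\to G[V]$ pointwise on $\Omega$.

Suppose that $V$ has coefficients in $\I$. Then $G_\ep[V]$ is a finite sum of elements of $\I$ multiplied by functions holomorphic on a larger concentric ball or polydisc. Hence
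\begin{equation}\label{unif}
G_\ep[V]\text{ is a uniform limit on }\overline\Omega\text{ of polynomials in }\I.
\end{equation}

\begin{lem}\label{rep}
Let $V=\sum V_k$ be dominated, with $V_k$ of bidegree $(k,k)$. Suppose that $\nabla V=0$ and $V_0(\zeta,\zeta)=f(\zeta)$. Then there is a dominated form $\Xi$ such that
\begin{equation}\label{stokes}
G_\ep[V]=\int_\Omega\chi_\ep fg+\int_\Omega\db\chi_\ep\wedge\Xi\wedge g.
\end{equation}
In particular, $G[V]=f$.
\end{lem}

\begin{proof}
Use $\zeta$ and $v=\zeta-z$ as the variables. On forms which are homogeneous of degree $l$ in $v$ and of degree $k$ in $d\zeta$, put
$$\kappa=\frac1{l+k}\sum_jd\zeta_j\wedge\frac{\partial}{\partial v_j}\quad(l+k>0),\qquad \kappa=0\quad(l=k=0).$$
By Euler's identity, $\iota\kappa+\kappa\iota=1$ when $l+k>0$. Also $\kappa$ anticommutes with $\db$. So $\Xi=\kappa V$ satisfies $\nabla\Xi=V-f(\zeta)$. It is dominated because $\kappa$ commutes with affine substitutions.

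The $(m,m)$ part of $\nabla(\chi_\ep\Xi\wedge g)$ is exact and compactly supported, so its integral vanishes. This is \eqref{stokes}. For fixed $z\in\Omega$, the last term tends to $0$ with $\ep$, by \eqref{size} and dominated convergence.
\end{proof}

\subsection{\sf The estimates}
Let $1<p<\infty$ and $1/p+1/p'=1$. We show that the functions $G_\ep[U]$ are bounded in the space to which $f$ belongs. We may assume that $f\ne0$.

\smallskip\noindent\textsf{The Bergman spaces.} Let $f\in\mathcal A^p_\lambda(\Omega)$, and put $\mathcal T\phi(z)=\int\phi|b|^{N_0}d\mu$. For large $N_0$, the operator $\mathcal T$ is bounded on the corresponding weighted $L^p$ space. This is \cite[Theorem 2.10]{zhu}, applied in each variable in the case of the polydisc. The reproducing formula shows that $\Phi=\mathcal T|f|$ is a majorant. If $N\ge N_0+n$, then $|G_\ep[U]|\le C\mathcal T\Phi$ by \eqref{size}, which is the required bound.

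\smallskip\noindent\textsf{The Hardy space of the ball.} Take $\Phi=\Pi[|f|]$ and use \eqref{stokes}. The first term multiplies the homogeneous part of $f$ of degree $k$ by a number $c_k$. This number is the mean of $\chi((1-r^2)/\ep)$ for the measure $r^{2k+2m-1}(1-r^2)^{N-m}dr$ on $[0,1]$. Thus $1\ge c_0\ge c_1\ge\dots\ge0$. Summation by parts and the theorem of M.~Riesz, applied on slices, bound the first term by $C\|f\|_p$.

For $|z|=1$, the Poisson--Szeg\H o kernel is $|b|^{2m}\delta^{-m}$. Let $N\ge n+2m$. By \eqref{size}, the pairing of the second term with $u\in L^{p'}(\partial\B^m)$ is at most
$$\frac C\ep\int_{\ep\le\delta\le2\ep}\Pi[|f|]\,\Pi[|u|]\,dV\le C\|f\|_p\|u\|_{p'}.$$
Here we used the fact that $\Pi$ contracts the $L^p$ and $L^{p'}$ norms on each concentric sphere \cite[Theorem 3.3.4]{rud}.

\smallskip\noindent\textsf{The Hardy space of the polydisc.} Again take $\Phi=\Pi[|f|]$. The following Carleson estimate is the reason for the choice \eqref{rho}. Let $e_j$ be $1/\ep$ times the indicator function of $\{\ep\le\delta_j\le2\ep\}$.

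\begin{lem}\label{carl}
For $u\in L^{p'}(\T^m)$, with $C$ independent of $\ep$ and $u$,
$$\int_{\D^m}\prod_j\Big(\frac1{\rho_j}+e_j\Big)\,\Pi[|f|]\,\Pi[|u|]\,dV\le C\|f\|_p\|u\|_{p'}.$$
\end{lem}

\begin{proof}
Let $\Gamma(\zeta)=\{x\in\T^m:|x_j-\zeta_j|<2\delta_j\text{ for all }j\}$. Its measure is comparable to $\prod\delta_j$. We claim that, on a subset $\Gamma'(\zeta)$ of at least half this measure,
\begin{equation}\label{remez}
C^{-1}|P|_\zeta\le|P(x)|\le C|P|_\zeta\qquad(P\in\mathcal F).
\end{equation}
The upper bound holds on all of $\Gamma(\zeta)$, since the degrees are bounded. The lower bound is an inequality of Remez type. Start at a point $z\in Q(\zeta)$ with $|P(z)|=|P|_\zeta$, and replace $z_1$ by $x_1$. Suppose that $x_1$ is at distance at least $\theta\delta_1$ from the zeros of $P(\cdot,z_2,\dots,z_m)$. Since $|z_1-x_1|\le3\delta_1$, the modulus of $P$ drops by a factor of at most $(1+3/\theta)^{\deg P}$. The excluded $x_1$ form a proportion $O(\theta)$ of their arc. Repeating this in the other variables, with $\theta$ small, proves the claim.

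For almost every $x\in\T^m$, define $\rho_j(x)$ by \eqref{rho}, with $|P(x)|$ in place of $|P|_\xi$. If $x\in\Gamma'(\zeta)$, then $\rho_j(x)$ is comparable to $\rho_j(\zeta)$ by \eqref{remez}. In particular, $\delta_j\le C\rho_j(x)$.

Let $f^\sharp(x)$ and $u^\sharp(x)$ be the suprema of $\Pi[|f|]$ and $\Pi[|u|]$ over $\{\zeta:x\in\Gamma(\zeta)\}$. Insert the inequality $1\le C(\prod\delta_j)^{-1}\int_{\Gamma'(\zeta)}dx$ and change the order of integration. The integral in the lemma is then at most
$$C\int_{\T^m}f^\sharp u^\sharp\prod_j\bigg(\int_{|x_j-\zeta_j|<2\delta_j,\ \delta_j\le C\rho_j(x)}\Big(\frac1{\rho_j(x)}+e_j\Big)\frac{dA(\zeta_j)}{\delta_j}\bigg)dx.$$
The integral of $dA/\delta_j$ over the part of the cone where $\delta_j\le t$ is $O(t)$. So each inner integral is bounded. Finally, $f^\sharp$ and $u^\sharp$ are controlled by iterated Hardy--Littlewood maximal functions, which are bounded on $L^p$ and $L^{p'}$.
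\end{proof}

\begin{lem}\label{hardy}
If $V$ is dominated, then $\sup_\ep\|G_\ep[V]\|_{H^p(\D^m)}<\infty$.
\end{lem}

\begin{proof}
Let $V_{S,\alpha}(\zeta)$ be the coefficient of $(z-\zeta)^\alpha d\zeta_S\wedge d\bar\zeta_S$ in $V$. Write $\db_T=\prod_{j\in T}\partial/\partial\bar\zeta_j$. Since $V$ is dominated,
\begin{equation}\label{coef}
|\db_T(\chi_\ep V_{S,\alpha})|\le C\Phi\,\rho^{-\alpha}\prod_{j\in S}\rho_j^{-2}\prod_{j\in T}\Big(\frac1{\rho_j}+e_j\Big).
\end{equation}
The function $G_\ep[V]$ is a finite linear combination of the integrals
$$\int\chi_\ep V_{S,\alpha}\,(z-\zeta)^\alpha\prod_{j\in S}b_j^N\prod_{j\notin S}k_j\ dV.$$
Fix one of them, and let $T=\{j\notin S:\alpha_j=0\}$. For $j\in T$ we have $k_j=\partial\tilde k_j/\partial\bar\zeta_j$, where
$$\tilde k_j=\frac{b_j^N-1}{z_j-\zeta_j}=\frac{\bar\zeta_j}{1-z_j\bar\zeta_j}\,(1+b_j+\dots+b_j^{N-1}).$$
Integrate by parts in these variables, and then pair with $u\in H^{p'}(\D^m)$ on $\T^m$.

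Since $u$ is holomorphic in $z_j$, the first summand $\bar\zeta_j/(1-z_j\bar\zeta_j)$ of $\tilde k_j$ may be replaced in the pairing by $\bar\zeta_j\Pi_j$. Here $\Pi_j=(1-|\zeta_j|^2)/|1-z_j\bar\zeta_j|^2$ is the Poisson kernel. For $|z_j|=1$ we have $|z_j-\zeta_j|=|1-z_j\bar\zeta_j|$. So, if $N\ge n+2$, the kernel in the $j$th variable is bounded by
$$C\delta_j^{\alpha_j+1}\Pi_j\ \ (j\in S),\qquad C\delta_j^{\alpha_j-1}\Pi_j\ \ (j\notin S\cup T),\qquad C\Pi_j\ \ (j\in T).$$
Multiply these bounds by \eqref{coef}. Recall that $\delta_j\le C\rho_j$, and that $\alpha_j\ge1$ for $j\notin S\cup T$. Each variable then contributes at most $C(1/\rho_j+e_j)\Pi_j$. Lemma \ref{carl} gives $|\langle G_\ep[V],u\rangle|\le C\|u\|_{p'}$. This suffices, since the Riesz projection is bounded on $L^{p'}(\T^m)$.
\end{proof}

In each of the three cases, the functions $G_\ep[U]$ are bounded in a reflexive space, and they converge pointwise to $f$ by Lemma \ref{rep}. So they converge weakly to $f$. By \eqref{unif} they lie in the closure of $\I$, which is weakly closed. In view of \eqref{contr}, and since the zero ideal is trivial, we have proved our main result.

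\begin{thm}\label{main}
Let $\Omega$ be $\D^m$ or $\B^m$, $m\ge1$. Let $\cH$ be $H^p(\Omega)$ or $\mathcal A^p_\lambda(\Omega)$, $1<p<\infty$. For every ideal $\I\subseteq\C[\underline z]$, the closure of $\I$ in $\cH$ is
$$\{f\in\cH:f_w\in\I\cO_w\text{ for all }w\in\Omega\}.$$
\end{thm}

For a radical ideal, $[\I]$ thus consists of all the functions in $\cH$ which vanish on $V(\I)\cap\Omega$. For any ideal and $p=2$, the quotient module $[\I]^\perp$ is the closed span of the vectors representing the functionals $f\mapsto q(D)f|_w$, where $w\in\Omega$ and $q\in\mathbb V_w(\I)$.

\section{The Rigidity theorem}\label{srig}

The theorem below applies to the Hardy module and to every larger module, in particular to all the weighted Bergman modules.

\begin{thm}\label{rigid}
Let $\Omega$ be $\D^m$ or $\B^m$, and let $\cH$ be a module on $\Omega$ which contains $H^p(\Omega)$ for some $p<\infty$. Let $\I$ and $\tI$ be arbitrary polynomial ideals.
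\begin{enumerate}
\item We have $[\I]=[\I^\Omega]$ and $[\I]\cap\C[\underline z]=\I^\Omega$. Thus $\I$ is relatively closed in $\C[\underline z]$ if and only if all its algebraic components meet $\Omega$.
\item If $V(\I)\cap\Omega$ and $V(\tI)\cap\Omega$ have dimension at most $m-2$, then the following are equivalent:
\begin{enumerate}
\item $[\I]$ and $[\tI]$ are unitarily equivalent;
\item there are bounded module maps with dense range from each to the other;
\item $\I^\Omega=\tI^\Omega$;
\item $[\I]=[\tI]$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $p>1$. The inclusion $H^p(\Omega)\subseteq\cH$ is continuous by the closed graph theorem. By Theorem \ref{main}, each $q\in\I^\Omega$ is in the closure of $\I$ in $H^p(\Omega)$, and hence in $[\I]$. With \eqref{contr}, this proves (1) and the implication (c)$\Rightarrow$(d). The implications (d)$\Rightarrow$(a)$\Rightarrow$(b) are obvious.

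The remaining one is the familiar argument of \cite{dpsy,bm}. Let $X:[\I]\to[\tI]$ be a module map with dense range. For $q,q'\in\I$ we have $qXq'=q'Xq$. So $Xq=\phi q$ for a single function $\phi$, holomorphic on $\Omega\setminus V(\I)$. By the assumption on the dimension, $\phi$ extends holomorphically to $\Omega$. Hence $X$ maps $\I$, and therefore $[\I]$, into $\cH(\I)$. As the range is dense, $\tI\subseteq\cH(\I)$, and so $\tI^\Omega\subseteq\I^\Omega$. By symmetry, (b) implies (c).
\end{proof}

For the Hardy modules, the assumption on the dimension can be removed as well. Write non-zero ideals in their Beurling forms $\I=h\mathcal J$ and $\tI=\tilde h\widetilde{\mathcal J}$, where $h$ and $\tilde h$ are the greatest common divisors. Consider the condition
\begin{equation}\label{guo}
|hq|=|\tilde h\tilde q|\text{ on }\T^m\text{ for some polynomials }q,\tilde q\text{ with no zeros in }\D^m.
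\end{equation}
Guo \cite{guo} proved that $[\I]$ and $[\tI]$ are unitarily equivalent in $H^2(\D^m)$ if and only if \eqref{guo} holds and $[h\mathcal J]=[h\widetilde{\mathcal J}]$. He also proved that in $H^2(\B^m)$, $m\ge2$, they are unitarily equivalent only if they are equal. Theorem \ref{main} decides when these closures are equal. Cancelling $h$ in each $\cO_w$, we obtain the following.

\begin{cor}\label{class}
Let $m\ge2$, and let $\I$ and $\tI$ be any non-zero ideals. In $H^2(\D^m)$, the submodules $[\I]$ and $[\tI]$ are unitarily equivalent if and only if $\mathcal J^\Omega=\widetilde{\mathcal J}^\Omega$ and \eqref{guo} holds. In $H^2(\B^m)$, they are unitarily equivalent if and only if $\I^\Omega=\tI^\Omega$.
\end{cor}

The integral formula also solves Gleason's problem in $[\I]$. The additional weight in the proof is the one used for division in \cite{ber}.

\begin{prop}
For every ideal $\I$, the submodule $[\I]$ of $H^2(\D^m)$ is in $\mathfrak B_1(\Omega^*)$. In fact, $[\I]=\I_\ell+\mathfrak m_w[\I]$ for all $w\in\D^m$.
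\end{prop}

\begin{proof}
Let $0\ne f\in[\I]$, and let $U$ be the form of Proposition \ref{patch}, with $\Phi=\Pi[|f|]$. Choose $\theta\in C_c^\infty(\D^m)$ equal to $1$ near $w$. Put $s_j=(1-\theta)(\bar\zeta_j-\bar w_j)/|\zeta-w|^2$ and
$$Y=\Big(1-\nabla\sum_j s_jd\zeta_j\Big)^{m+1}=\Big(\theta+\sum_j(z_j-w_j)s_j+\sum_j\db s_j\wedge d\zeta_j\Big)^{m+1}.$$
The $(m+1)$st power of a $(1,1)$-form vanishes. Hence $Y=(\theta+\sum_j(z_j-w_j)s_j)Y'$, where $Y'$ is smooth on the closed polydisc and polynomial in $z$. Since $\rho_j\le1$, multiplication by these smooth forms preserves domination. Lemma \ref{rep}, applied to $U\wedge Y$, gives
$$f=G[\theta U\wedge Y']+\sum_j(z_j-w_j)\,G[s_jU\wedge Y'].$$
Each $G[s_jU\wedge Y']$ is in $[\I]$, by \eqref{unif} and Lemma \ref{hardy}. The first term is $\sum_i q_ih_i$, where the $q_i$ form a basis of $\I_\ell$ and the $h_i$ are holomorphic on a larger polydisc. Expanding each $h_i$ about $w$, we see that this term is in $\I_\ell+\mathfrak m_w[\I]$.
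\end{proof}

\section{Examples}

The first example shows that some hypothesis on the module is needed in Theorem \ref{rigid}. It is a polydisc version of an example in \cite{ms}.

\begin{ex}
Let $\cH_s$ be the module on $\D^m$, $m\ge2$, with norm given by
$$\|f\|^2=\sum_\alpha|\hat f(\alpha)|^2\prod_j(1+\alpha_j)^s.$$
For $s\le0$ it contains $H^2(\D^m)$, and Theorem \ref{rigid} applies. Now let $s>1/(m-1)$ and $\I=\langle1-z_1\cdots z_{m-1},\,z_m\rangle$. This ideal has no zeros in $\D^m$, so $\I^\Omega=\C[\underline z]$. However, the functional $f\mapsto\sum_k\hat f(k,\dots,k,0)$ is bounded on $\cH_s$, annihilates $\I$, and does not annihilate $1$. So $[\I]\ne[\I^\Omega]$. Thus the conclusion of Theorem \ref{rigid} holds for $\cH_s$ in all dimensions if and only if $s\le0$.
\end{ex}

The second example extends Theorem \ref{main} to higher multiplicity, by the device of auxiliary variables from \cite[\S5]{sha}.

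\begin{ex}
Let $\mathcal N$ be a submodule of $\C[\underline z]^k$, and suppose that all the germs of $f\in H^2(\D^m)^k$ lie in $\mathcal N\cO_w$. Let $\I\subseteq\C[\underline z,t_1,\dots,t_k]$ be generated by the products $t_it_j$ and the sums $\sum t_iq_i$, $q\in\mathcal N$. Then $\sum t_if_i$ belongs locally to $\I$ on $\D^{m+k}$. By Theorem \ref{main}, it is a limit in $H^2(\D^{m+k})$ of polynomials in $\I$. Taking the parts linear in $t$, we see that $f$ is in the closure of $\mathcal N$.

Passing to Taylor coefficients and orthogonal complements gives an equivalent statement. For any system of linear partial difference equations with constant coefficients on $\mathbb Z_+^m$, the exponentially decaying exponential-polynomial solutions span a dense subspace of the square summable solutions.
\end{ex}

\end{document}
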